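# Morphisms of Multiplicative Unitaries and Homomorphisms of Convolution Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two legs of the multiplicative unitary of a locally compact group $G$ are the algebras $L^1(G)$ and $A(G)$. We will recover morphisms from homomorphisms of these algebras, with no assumption on norms, involutions or complete boundedness. We prove that two discrete groups, or two Lie groups, with isomorphic $L^1$-algebras are isomorphic up to finite index and finite normal subgroups, and that ICC groups are determined exactly. We also find all homomorphisms from $A(G)$ to $B(H)$ for connected $H$, where $A(G)$ may be replaced by the convolution algebra of any locally compact quantum group.

## 0. Introduction

The slices of a multiplicative unitary $V$ form two convolution algebras $A(V)$ and $\hat A(V)$ (see [1]). For a locally compact group $G$, these are the Fourier algebra $A(G)$ and the group algebra $L^1(G)$. In [20], Ng asked which maps between the algebras attached to multiplicative unitaries should count as morphisms. He proposed birepresentations, identified them with certain Hopf \*-homomorphisms, and showed that for groups they are the continuous homomorphisms (see also [18]). Birepresentations induce homomorphisms of convolution algebras. Whether a bare algebra homomorphism has to come from a morphism is the homomorphism problem of abstract harmonic analysis.

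For abelian groups this problem was solved by Beurling and Helson [2] and Cohen [4]. Host [12] treated $A(G)$ for virtually abelian $G$. The other general results known to us all assume something about the map. For $L^1(G)$, it is contractive in [25] and [10], and has norm close to one in [16]. For $A(G)$, it is isometric in [24], contractive in [21], completely bounded in [13], and has norm close to one in [17]. The extensions to Kac algebras [8] and to locally compact quantum groups [6] concern isometries.

In this paper, we will make no such assumption. We show that if $G$ and $H$ are discrete groups or Lie groups and $L^1(G)\cong L^1(H)$ as algebras, then $G$ and $H$ are isomorphic up to finite index and finite normal subgroups (Theorem 3.1). For ICC groups, every isomorphism is composed of a group isomorphism, a character and an inner automorphism (Theorem 3.3). Both results come from a structure theorem for arbitrary bounded representations in $\ell^1(H)$ (Theorem 2.2).

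For the other leg, we show that if $H$ is connected, then every non-zero homomorphism from $A(G)$ to the Fourier–Stieltjes algebra $B(H)$ comes from a morphism, up to translation and inversion (Theorem 4.1). The same holds with any locally compact quantum group in place of $G$ (Corollary 4.6).

The earlier idea closest to Section 2 is the averaging argument behind the height criterion of Ioana, Popa and Vaes [14], which concerns unitaries in ICC group factors. We combine a similar averaging with an extremal problem, treated by the method of Brezis and Lieb [3]. Section 4 reduces to Cohen's theorem and to the Heisenberg group by rescaling.

We do not solve the problem for two arbitrary multiplicative unitaries: in each of our results, at least one of them comes from a group.

## 1. Preliminary and Notations

Algebra homomorphisms are complex linear and need not preserve involutions. Isomorphisms of group algebras are automatically bounded, by Johnson's uniqueness of norm theorem. Homomorphisms from a Banach algebra into $B(H)$ are also bounded, by Gelfand theory. We write $G_d$ for $G$ with the discrete topology. A group is *ICC* if all its non-trivial conjugacy classes are infinite.

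**Remark 1.1:** If a finite dimensional subspace of $\ell^2(X)$ is invariant under a group of permutations of $X$, then it is supported on finite orbits. Indeed, for an orthonormal basis $(x_i)$, the function $\sum|x_i|^2$ is invariant and summable.

**Lemma 1.2:** A uniformly bounded group of operators on a Hilbert space has a fixed point in every non-empty closed convex invariant set.

**Proof:** The norm $\sup_T\|T\xi\|$ is invariant and equivalent to the given one. By the parallelogram law it is uniformly convex. Hence the set has a unique element of least norm. ∎

Let $j:\Sigma\to\Lambda$ be a homomorphism with dense range from a group to a locally compact group, and let $\pi$ be a unitary representation of $\Sigma$. A vector $\xi$ is *$j$-continuous* if $\pi(\sigma)\xi\to\xi$ as $j(\sigma)\to e$. These vectors form a closed invariant subspace, on which $\pi$ extends to a strongly continuous representation of $\Lambda$. The next lemma goes back to [7].

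**Lemma 1.3:** The projection $P$ onto the $j$-continuous vectors is the weak limit of a net $\pi(\mu_i)$, where the $\mu_i$ are finitely supported probability measures on $\Sigma$ and $j(\operatorname{supp}\mu_i)\to e$.

**Proof:** Let $\mathcal S$ be the intersection, over the neighbourhoods $O$ of $e$, of the weakly closed convex hulls of $\pi(j^{-1}(O))$. It is a weakly compact, convex, self-adjoint semigroup of contractions, and its fixed vectors are exactly the $j$-continuous ones. For $T_1,\dots,T_m\in\mathcal S$, the powers of $\frac1{4m}\sum(2+T_i+T_i^*)$ converge strongly to the projection onto the common fixed vectors of the $T_i$. These projections decrease to $P$, so $P\in\mathcal S$. ∎

We also recall the following known results.

**Proposition 1.4:** (a) [9] The unit ball of $B(H_d)$ is closed under pointwise limits, and $B(H)=B(H_d)\cap C(H)$ isometrically. For a closed normal subgroup $N$, the algebra $B(H/N)$ consists isometrically of the functions in $B(H)$ that are constant on cosets of $N$.

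(b) (B. H. Neumann) A group is not a finite union of cosets of subgroups of infinite index.

(c) ([4]; see [22, Chapter 4]) Let $F:A\to A'$ be a map between discrete abelian groups such that $\|\chi\circ F\|_{B(A)}$ is bounded over the characters $\chi$ of $A'$. Then $A$ is a finite union of pieces, each obtained from a coset by removing finitely many cosets of infinite index in it. On each piece, $F$ agrees with an affine map defined on that coset.

(d) [11] A locally compact group with cocompact centre has an open subgroup $\mathbb R^k\times K$ with $K$ compact.

(e) [19] Every locally compact group has an open subgroup with arbitrarily small compact normal subgroups whose quotients are Lie groups. In a connected locally compact group, the one-parameter subgroups generate a dense subgroup, and every compact subgroup lies in a compact connected one.

## 2. Bounded Representations in $\ell^1(H)$

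In this section $G$ and $H$ are discrete groups, and $g\mapsto w_g$ is a homomorphism from $G$ to the invertible elements of $\ell^1(H)$, with $\|w_g\|_1\le C$. The group $\Gamma=G\times H$ acts on each $\ell^p(H)$ by
$$(g,h)\xi=w_g*\xi*\delta_{h^{-1}},$$
and these operators have norm at most $C$. We regard $G$ and $H$ as subgroups of $\Gamma$.

**Definition 2.1:** Let $W\subseteq\ell^1(H)$ be a non-zero finite dimensional subspace. Let $\Sigma_W\subseteq\Gamma$ be its stabiliser, with projections $G_W\subseteq G$ and $H_W\subseteq H$. We call $W$ *elementary* if $G_W$ has finite index in $G$.

By Remark 1.1, the group $F_W=\Sigma_W\cap H$ is finite. Thus $\Sigma_W$ defines a surjective homomorphism $\theta_W:G_W\to H_W/F_W$. The following theorem says that $w$ is built from such homomorphisms.

**Theorem 2.2:** The elementary subspaces span a dense subspace of $\ell^2(H)$.

We need several lemmas. The quadratic form in the first one is an instance of the unitarisation in [23].

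**Lemma 2.3:** For $m=1,2$ there is $\Xi\in\ell^1(H^{2m}/H)$, where $H$ acts diagonally on the right, such that
$$Q_m(\xi)=\sum_{a\in H^{2m}}\Xi(aH)\prod_{i=1}^m\xi(a_{2i-1})\overline{\xi(a_{2i})}$$
is $\Gamma$-invariant on $\ell^2(H)$ and satisfies $C^{-2m}\|\xi\|_{2m}^{2m}\le Q_m(\xi)\le C^{2m}\|\xi\|_{2m}^{2m}$.

**Proof:** For any $\Xi$, the displayed sum is $H$-invariant, and is bounded by $\|\Xi\|_1\|\xi\|_{2m}^{2m}$ by Hölder's inequality. Replacing $\xi$ by $w_g*\xi$ amounts to replacing $\Xi$ by
$$(T_g\Xi)(aH)=\sum_{b\in H^{2m}}\Xi(baH)\prod_i w_g(b_{2i-1})\overline{w_g(b_{2i})}.$$
The $T_g$ form a group of operators, bounded by $C^{2m}$ on $\ell^1$ and on $\ell^2$. The point mass $\Xi_0$ at the trivial coset gives the form $\|\xi\|_{2m}^{2m}$.

By Lemma 1.2, the $\ell^2$-closed convex hull of the $T_g\Xi_0$ contains a fixed point $\Xi$. By Fatou's lemma, $\|\Xi\|_1\le C^{2m}$. The two inequalities pass to the limit for finitely supported $\xi$, and extend by continuity. ∎

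Put $q=Q_1$ and $Q=Q_2$. Then $q(\xi)=\langle\varrho*\xi,\xi\rangle$, where $\varrho\in\ell^1(H)$ is positive and invertible as an operator, and
$$w_g^**\varrho*w_g=\varrho. \tag{1}$$
For the rest of this section $\ell^2(H)$ carries the Hilbert norm $q^{1/2}$, so that $\Gamma$ acts by unitaries.

Fix a non-zero closed $\Gamma$-invariant subspace $\mathcal K$. Let $\Omega$ be the set of maximisers of $Q$ on the unit sphere of $\mathcal K$, and let $\Omega_\varepsilon=\{\xi\in\Omega:|\xi(e)|\ge\varepsilon\}$.

**Lemma 2.4:** The set $\Omega$ is non-empty, $\Omega_\varepsilon$ is compact for every $\varepsilon>0$, and $\Omega=H\Omega_c$ for some $c>0$.

**Proof:** Let $M>0$ be the supremum of $Q$ on the sphere. On the sphere we have $Q(\xi)\le C^6\|\xi\|_\infty^2$. So there is $c>0$ such that every unit vector with $Q(\xi)\ge M/2$ has an $H$-translate with $|\xi(e)|\ge c$. It remains to show that a maximising sequence with $|\xi_n(e)|\ge\varepsilon$ has a convergent subsequence.

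We may assume that $\xi_n\to\xi\ne0$ weakly. Put $r_n=\xi_n-\xi$. For all $a,b\in H$, we have $\sum_h|\xi(ah)r_n(bh)|\to0$. Since $\Xi$ is summable, the mixed terms in $Q(\xi+r_n)$ tend to zero by dominated convergence. Hence
$$Q(\xi_n)=Q(\xi)+Q(r_n)+o(1).$$
If $t=q(\xi)$, then $q(r_n)\to1-t$, and so $M\le Mt^2+M(1-t)^2$. As $t>0$, this forces $t=1$. Thus $\xi_n\to\xi$. ∎

**Lemma 2.5:** Let $x\in\Omega_c$. There are a subgroup $\Sigma\subseteq\Gamma$, whose projection to $G$ has finite index, and a homomorphism $j:\Sigma\to\Lambda=\mathbb R^k\times K$ with dense range and $K$ compact, such that:

(i) $x$ is $j$-continuous;

(ii) every finite index subgroup of $\Sigma$ is the preimage of an open subgroup of $\Lambda$;

(iii) if $k>0$, then $j(z)\notin K$ for some $z\in\Sigma\cap H$.

**Proof:** Let $D=\{\gamma:q(\gamma x-x)^{1/2}<c/(4C)\}$. This set is symmetric and $D^2x\subseteq\Omega_{c/2}$. If $S\subseteq\Gamma$ and $Sx$ is totally bounded, then $S\subseteq S_0D$ for a finite set $S_0\subseteq S$. We apply this to $D^2$ and to $\{\gamma:\gamma x\in\Omega_c\}$. It follows that every $D^nx$ is totally bounded, and that
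$$\Gamma=HS_1D\quad\text{for a finite set }S_1. \tag{2}$$

Let $\Gamma_0$ be the group generated by $D$. Let $L$ be the strong closure of its image in the unitary group of $\overline{\operatorname{span}}\,\Gamma_0x$. For each $\xi$ in this space, $D\xi=D^{-1}\xi$ is totally bounded. Hence the closure of the image of $D$ is compact. It is also a neighbourhood of the identity, so $L$ is locally compact and compactly generated.

Let $\Delta$ be the image of $H\cap\Gamma_0$ in $L$. It is discrete, because $h\in H\cap D$ implies $|x(h)|\ge c/2$. It is normal, and it is cocompact by (2). Therefore $\Delta$ is finitely generated. Each element of a discrete normal subgroup has an open centraliser, so the centraliser $L_1$ of $\Delta$ is open.

The group $\Delta$ meets every open subgroup of $L$ cocompactly. In particular $L_1$ has cocompact centre. By Proposition 1.4(d), it has an open subgroup $\mathbb R^k\times K_0$ with $K_0$ compact. Let $\Sigma\subseteq\Gamma_0$ be the preimage of this subgroup. Finitely many left cosets of $\Sigma$ cover $D$. So by (2), the projection of $\Sigma$ to $G$ has finite index.

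Finally, let $\hat\Sigma$ be the profinite completion of $\Sigma$, and let $\Lambda$ be the closure of the image of $\Sigma$ in $\mathbb R^k\times K_0\times\hat\Sigma$. Every closed finite index subgroup of $\mathbb R^k\times K_0$ contains $\mathbb R^k$. Hence $\Lambda$ contains $\mathbb R^k$, and $\Lambda=\mathbb R^k\times K$ with $K$ compact. Properties (i) and (ii) hold by construction, and (iii) holds by the cocompactness of $\Delta$. ∎

Let $P$ be the projection onto the space $\mathcal V$ of all $j$-continuous vectors in $\ell^2(H)$, and let $U$ be the representation of $\Lambda$ on $\mathcal V$. By Lemma 1.3 and Fatou's lemma, $P$ has norm at most $C$ on $\ell^1(H)$. Thus
$$E=P\ell^1(H)=\mathcal V\cap\ell^1(H)$$
is closed in $\ell^1(H)$ and dense in $\mathcal V$. We give $E$ the $\ell^1$-norm. Again by Fatou's lemma, each $U_l$ has norm at most $C$ on $E$.

Let $N$ be the subgroup of those elements of $H$ which commute with some finite index subgroup of $\Sigma$. By Lemmas 2.5(ii) and 1.3, $N$ commutes with $P$. It also commutes with $U_t$ for $t\in\mathbb R^k$, since $t$ lies in every open subgroup of $\Lambda$.

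**Lemma 2.6:** (a) $U$ is strongly continuous on $E$.

(b) If a bounded sequence of operators $T_n$ on $E$ commutes with $N$ and tends strongly to zero, then $\|T_n\|\to0$.

**Proof:** (a) Let $\xi\in E$, let $l_i\to e$, and put $\xi_i=U_{l_i}\xi$ and $s=\sup_l\|U_l\xi\|_1$. For fixed $l$, we have $U_l\xi_i\to U_l\xi$ pointwise. Hence
$$s\ge\|U_l\xi_i\|_1=\|U_l\xi\|_1+\|U_l(\xi_i-\xi)\|_1+o(1).$$
This gives $\limsup\|\xi_i-\xi\|_1\le C(s-\|U_l\xi\|_1)$, which can be made arbitrarily small.

(b) The number $\|T_nP\delta_b\|_1$ depends only on $bN$, and $\|T_n\|\le\sup_b\|T_nP\delta_b\|_1$. So it suffices to prove that
$$\sum_{bN\in H/N}\|P\delta_b\|_1\le C. \tag{3}$$

Let $(g,h)\in\Sigma$ act on $\ell^2(H\setminus N)$ by conjugation with $h$. This representation has no non-zero $j$-continuous vector. Indeed, the finite set on which such a vector has largest modulus would be preserved by the preimage of an open subgroup of $\Lambda$. Open subgroups of $\Lambda$ have finite index, so this set would lie in $N$.

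Apply Lemma 1.3 to the direct sum of our two representations of $\Sigma$. We obtain measures $\mu_i$ whose averages converge to $P$, and such that
$$\mu_i\{(g,h):hbh^{-1}=b'\}\to0\qquad(b\notin N,\ b'\in H). \tag{4}$$
Let $b_1,\dots,b_m$ lie in distinct cosets $bN$, and let $A\subseteq H$ be finite. Then
$$\sum_r\sum_{a\in A}|((g,h)\delta_{b_r})(a)|=\sum_r\sum_{a\in A}|w_g(ahb_r^{-1})|.$$
This is always at most $mC$, and it is at most $C$ if the points $ahb_r^{-1}$ are distinct. A coincidence requires $hb_s^{-1}b_rh^{-1}\in A^{-1}A$ for some $r\ne s$. By (4), the $\mu_i$-measure of this event tends to zero. Averaging and passing to the limit gives (3). ∎

**Lemma 2.7:** $k=0$.

**Proof:** Suppose not, and take $z$ as in Lemma 2.5(iii). Write $j(z)=(t,\kappa)$ with $t\ne0$. Then $z$ has infinite order. By Lemma 2.6, the bounded group $R_s=U_{st}$ is norm continuous on $E\ne0$. Hence $R_s=e^{isT}$ for a bounded operator $T$ with real spectrum. Let $p$ be the largest point of this spectrum.

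For a finite measure $\nu$ on $\mathbb R$, put $R(\nu)=\int R_s\,d\nu(s)$ and $\hat\nu(y)=\int e^{isy}d\nu(s)$. By standard spectral theory, $\|R(\nu)\|\ge|\hat\nu(p)|$, and $R(\nu)=0$ if $\hat\nu$ vanishes near the spectrum of $T$.

Let $f_\delta\in L^1(\mathbb R)$ have as transform the triangle of height one on $[p-\delta,p+\delta]$. Then $\|f_\delta\|_1=1$ and $\|R(f_\delta)\|\ge1$. We will show that $R(f_\delta)\to0$ strongly as $\delta\to0$, contradicting Lemma 2.6(b).

Since $\kappa$ generates a compact abelian group, the eigenvectors of $U_\kappa$ span a dense subspace of $E$. So let $U_\kappa\xi=\zeta\xi$, where $|\zeta|=1$. Choose $f\in L^1(\mathbb R)$ with $\hat f=1$ near $p$ and $\operatorname{supp}\hat f\subseteq[p-1,p+1]$, and put $\eta=R(f)\xi$. Then
$$R(\nu)\eta=0\quad\text{whenever }\hat\nu\text{ vanishes near }[p-1,p]. \tag{5}$$
Let $\nu_\delta\in\ell^1(\mathbb Z)$ have as transform the $2\pi$-periodisation of $\hat f_\delta$. For small $\delta$, we have $R(f_\delta)\xi=R(f_\delta)\eta=R(\nu_\delta)\eta$. Moreover, $R_n\eta=\bar\zeta^nz^n\eta$ for $n\in\mathbb Z$.

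Decompose $H$ into cosets of $\langle z\rangle$. Then $\ell^1(H)$ becomes an $\ell^1$-sum of copies of $A(\mathbb T)$, on which $\bar\zeta z$ acts as multiplication by $e^{iy}$. By (5), each component $\phi$ of $\eta$ vanishes outside the arc $[p-1,p]$. By continuity, $\phi(p)=0$. Wiener's lemma [22, Section 2.6] gives $\|\hat\nu_\delta\phi\|_{A(\mathbb T)}\to0$. Since $\|\nu_\delta\|_1=1$, dominated convergence shows that $R(\nu_\delta)\eta\to0$. ∎

**Proof:** (Theorem 2.2) The group $\Gamma$ permutes the elementary subspaces. So the orthogonal complement $\mathcal K$ of their span is invariant. If $\mathcal K\neq0$, the lemmas above give a non-zero $x\in\mathcal K\cap\mathcal V$, with $\Lambda$ compact. By Lemma 2.6(a) and the Peter–Weyl theorem, the finite dimensional $\Sigma$-invariant subspaces of $E$ span a dense subspace of $E$, and hence of $\mathcal V$. They are elementary, so $x$ is orthogonal to itself, a contradiction. ∎

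## 3. An Isomorphism Theorem for Group Algebras

**Theorem 3.1:** Let $G$ and $H$ be both discrete groups, or both second countable Lie groups. Suppose that $L^1(G)$ and $L^1(H)$ are isomorphic as algebras. Then there are open finite index subgroups $G_1\subseteq G$ and $H_1\subseteq H$, with finite normal subgroups $F$ and $F'$ respectively, such that $G_1/F\cong H_1/F'$ as topological groups.

The discrete case is contained in the following more precise statement.

**Proposition 3.2:** Let $\Phi:\ell^1(G)\to\ell^1(H)$ be an algebra isomorphism, and let $W$ be elementary for $w_g=\Phi(\delta_g)$. Then $\Sigma_W\cap G$ is finite and $H_W$ has finite index in $H$.

**Proof:** We identify the two algebras, so that $(g,h)x=gxh^{-1}$. Remark 1.1, applied in $\ell^2(G)$, shows that $\Sigma_W\cap G$ is finite.

Let $\tau(x)$ be the coefficient of $x$ at the identity with respect to the basis $G$. We claim that $\tau(h)\to0$ as $h\to\infty$ in $H$. Apply Theorem 2.2 with $G$ and $H$, and left and right, interchanged. It shows that $\ell^2(G)$ is densely spanned by finite dimensional subspaces $W'$ of $\ell^1(G)$ for which $H_{W'}$ has finite index in $H$.

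Let $x\in W'$. Write $h\in H$ as $h_1^{-1}r$, with $(g_1,h_1)\in\Sigma_{W'}$ and $r$ in a fixed finite set. Then
$$xh=g_1^{-1}(g_1xh_1^{-1})r,$$
and $(g_1xh_1^{-1})r$ stays in a fixed compact set. Since $\Sigma_{W'}\cap H$ is finite, $g_1\to\infty$ as $h\to\infty$. Hence $\tau(xh)\to0$. The functionals $x\mapsto\tau(xh)$ are uniformly bounded on $\ell^2(G)$, so the claim follows by density. Expanding in the basis $H$, we deduce that
$$\tau(yh)\to0\ \text{ as }h\to\infty,\ \text{ uniformly for }y\text{ in compact subsets of }\ell^1(H). \tag{6}$$

Now take $0\ne x\in W$. The group $H$ acts boundedly on $\ell^\infty(G)$. So there is $c>0$ such that each $h\in H$ admits $g\in G$ with $|\tau(gxh)|\ge c$. Write $g=rg_1$, with $(g_1,h_1)\in\Sigma_W$ and $r$ in a fixed finite set. Then $gxh=yh_1h$, where $y=rg_1xh_1^{-1}$ lies in a fixed compact set. By (6), $h_1h$ lies in a fixed finite set. Thus $H_W$ has finite index. ∎

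**Proof:** (Theorem 3.1) In the discrete case, take any elementary $W$. Then $\theta_W$ induces an isomorphism $G_W/(\Sigma_W\cap G)\cong H_W/F_W$, and Proposition 3.2 applies.

In the Lie case, the isomorphism $\Phi$ extends to the multiplier algebras, which are the measure algebras $M(G)$ and $M(H)$ by [25]. The measures $m_g=\Phi(\delta_g)$ are bounded and weak\* continuous in $g$, and $\Phi(\mu)=\int m_g\,d\mu(g)$. Let $w_g\in\ell^1(H_d)$ be the atomic part of $m_g$. The non-atomic measures form an ideal, so $w$ is a bounded homomorphism. Moreover, $w_g(h)$ is a Borel function of $(g,h)$.

Let $W$ be elementary for $w$, and let $S\subseteq H$ be a countable set supporting it. The stabiliser $\Sigma_W$ is a Borel set: for a $q$-orthonormal basis $(x_i)$ of $W$, it is defined by $\sum_{i,r}|\langle\gamma x_i,\varrho*x_r\rangle|^2=\dim W$. So $G_W$ is a measurable subgroup of finite index, and is therefore open. The homomorphism $\theta_W$, with values in the Lie group $N_H(F_W)/F_W$, has Borel graph and is therefore continuous. In particular $H_W$ is $\sigma$-compact.

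We next show that $H_W$ is open. Otherwise $Z=SH_WS^{-1}$ is a null set. Then
$$\int_Dm_g(Z')\,dg=\int_{Z'}\Phi(1_D)=0$$
for all Borel sets $Z'\subseteq Z$ and all $D\subseteq G$ of finite measure. Hence $m_g|_Z=0$ for almost all $g$. But for $(g,h)\in\Sigma_W$, the non-zero space $w_g*W$ is supported in $Sh$. So $m_g$ has an atom in $Z$ for every $g\in G_W$, a contradiction.

It follows that $\dim H\le\dim G$. By symmetry the dimensions are equal. So the kernel of every $\theta_W$ is discrete, and hence countable.

If $(g_1,h_1)\in\Sigma_W$ and $r\in G$, then $w_{rg_1}*W$ is supported in $(\operatorname{supp}w_r)Sh_1$. Therefore, for $x\in W$ and $a\in H$, we have $(w_g*x)(a)=0$ for all but countably many $g$. By Theorem 2.2, the same holds for $x=\delta_e$. Consequently $\Phi$ maps non-atomic measures to non-atomic measures, and so does $\Phi^{-1}$.

Passing to the quotients, we see that $\delta_g\mapsto w_g$ is an isomorphism from $\ell^1(G_d)$ onto $\ell^1(H_d)$. Proposition 3.2 and the open mapping theorem complete the proof. ∎

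In particular, connected Lie groups with isomorphic group algebras are isomorphic modulo finite central subgroups. For ICC groups we can describe the isomorphisms themselves.

**Theorem 3.3:** Let $G$ and $H$ be discrete groups with $H$ ICC, and let $\Phi:\ell^1(G)\to\ell^1(H)$ be an algebra isomorphism. Then there are a group isomorphism $\theta:G\to H$, a character $\chi:G\to\mathbb T$ and an invertible $v\in\ell^1(H)$ such that
$$\Phi(\delta_g)=\chi(g)\,v*\delta_{\theta(g)}*v^{-1}\qquad(g\in G).$$

**Proof:** We omit convolution signs. Let $W$ be elementary, with $q$-orthonormal basis $x_1,\dots,x_n$. By (1), the span of the elements $x_i^*\varrho x_r$ is invariant under conjugation by $H_W$. This group has finite index and $H$ is ICC. So Remark 1.1 gives $x_i^*\varrho x_r=\delta_{ir}1$.

The elements $\varrho^{1/2}x_i$ are thus isometries with orthogonal ranges in the group von Neumann algebra of $H$, which is finite. Hence $n=1$, and $v=x_1$ is invertible with inverse $v^*\varrho\in\ell^1(H)$. Replace $w_g$ by $v^{-1}w_gv$. Since $F_W$ is trivial by the ICC condition, we now have $w_g\in\mathbb T\,\theta_W(g)$ for $g\in G_W$.

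Let $G_0\subseteq G_W$ be normal and of finite index in $G$. For $g\in G$ and $s\in G_0$, we have $w_gw_s=w_{gsg^{-1}}w_g$. So the summable function $|w_g|$ is invariant under
$$a\mapsto\theta_W(gsg^{-1})\,a\,\theta_W(s)^{-1}.$$
If $a$ and $b$ lie in its support, then $a^{-1}b$ has finitely many conjugates under the finite index subgroup $\theta_W(G_0)$. Hence $a=b$.

Thus $w_g=\chi(g)\delta_{\theta(g)}$ for all $g$, where $\chi$ and $\theta$ are homomorphisms. Boundedness gives $|\chi|=1$, and $\theta$ is bijective because $\Phi$ is. ∎

**Remark 3.4:** (a) Theorem 3.3 has no analogue for group rings, $C^*$-algebras or von Neumann algebras. All of these coincide for the non-isomorphic ICC groups $(\mathbb Z/4)\wr\mathbb Z$ and $(\mathbb Z/2)^2\wr\mathbb Z$.

(b) The finite subgroups in Theorem 3.1 are needed, since $G\times\mathbb Z/4$ and $G\times(\mathbb Z/2)^2$ have isomorphic group algebras. We do not know whether the passage to finite index subgroups is needed.

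## 4. Homomorphisms of Fourier Algebras

Let $G$ and $H$ be locally compact groups, and let $\Phi:A(G)\to B(H)$ be a non-zero homomorphism of norm $C$. The spectrum of $A(G)$ is $G$ by [9]. So there are a non-empty open set $O\subseteq H$ and a continuous map $\alpha:O\to G$ such that $\Phi(u)$ equals $u\circ\alpha$ on $O$ and vanishes elsewhere.

**Theorem 4.1:** If $H$ is connected, then $O=H$. Moreover, there are $g\in G$ and a continuous homomorphism $\theta:H\to G$ such that either $\alpha(h)=g\theta(h)$ for all $h$, or $\alpha(h)=g\theta(h)^{-1}$ for all $h$.

Conversely, every such map defines a contractive homomorphism.

In the next three lemmas, $G$ is a Lie group with Lie algebra $\mathfrak g$ and a left invariant Riemannian distance $d$. We fix a free ultrafilter $\omega$ on $\mathbb N$, and regard ultrapowers as discrete groups. Given positive numbers $\beta_n\to0$, let
$$\mathcal N=\{(g_n)\in G^\omega:\lim_\omega d(g_n,e)/\beta_n=0\}.$$

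**Lemma 4.2:** Let $\mathcal M\subseteq G^\omega$ be a subgroup containing $\mathcal N$ as a normal subgroup, with $\mathcal M/\mathcal N$ amenable. Let $\Phi_n:A(G)\to B(H)$ be homomorphisms of norm at most $C$, with associated maps $\alpha_n$. Let $\mathcal H\subseteq H^\omega$ be a subgroup such that $(\alpha_n(h_n))$ is defined and lies in $\mathcal M$ for all $(h_n)\in\mathcal H$. If $a:\mathcal H\to\mathcal M/\mathcal N$ is the resulting map, then
$$\|u\circ a\|_{B(\mathcal H)}\le C\|u\|_{B(\mathcal M/\mathcal N)}.$$

**Proof:** By amenability and Proposition 1.4(a), we may assume that $u=\langle\lambda(\cdot)\phi,\psi\rangle$, with $\phi,\psi\in\ell^2(\mathcal M/\mathcal N)$ finitely supported unit vectors.

Let $\xi_n\in L^2(G)$ be the normalised indicator of the ball of radius $\varepsilon\beta_n$ about $e$. For $(g_n)\in G^\omega$, the limit $\lim_\omega\langle\lambda(g_n)\xi_n,\xi_n\rangle$ is one if $(g_n)\in\mathcal N$. Otherwise it is zero for all small $\varepsilon$.

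Choose a representative $(m_n)$ of each $m\in\mathcal M/\mathcal N$. Put $\phi_n=\sum_m\phi(m)\lambda(m_n)\xi_n$, define $\psi_n$ likewise, and let $u_n=\langle\lambda(\cdot)\phi_n,\psi_n\rangle\in A(G)$. The function $(h_n)\mapsto\lim_\omega\Phi_n(u_n)(h_n)$ is a coefficient of an ultraproduct representation. For small $\varepsilon$, it has norm at most $C$ in $B(\mathcal H)$. It tends pointwise to $u\circ a$ as $\varepsilon\to0$. ∎

By a *line* we mean a curve $t\mapsto g\exp(tX)$.

**Lemma 4.3:** If $H=\mathbb R$, then $O=\mathbb R$ and $\alpha$ is a line.

**Proof:** It suffices to show that $\alpha$ is locally a line. Indeed, it then has a limit in $G$ at any finite endpoint of a component of $O$. This would put that endpoint in $O$, by the continuity of the functions $\Phi(u)$.

*Step 1: choice of scale.* For a short compact interval $J\subseteq O$, let $\beta(J)$ be the least uniform distance on $J$ between $\alpha$ and a line. The minimum exists, because a line that stays in a small ball throughout $J$ has $|J|\,\|X\|$ small.

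Since $\exp$ is a local diffeomorphism, the following holds for each $R$. Two lines of small speed that are $\varepsilon$-close on $[0,\frac12]$, with $\varepsilon$ small, are $c_R\varepsilon$-close on $[-R,R]$. We can therefore compare best lines along a chain of intervals that overlap by halves. In particular, there is $c>1$ such that each short interval $J$ contains an interval $J'$ of half its length with $\beta(J)\le c\beta(J')$.

Suppose that $\beta(I)>0$ for a short interval $I$. Then $I$ contains intervals of length $h_n=2^{-n}|I|$ with $\beta\ge c^{-n}\beta(I)$. Whenever a translation by at most $nh_n$ more than doubles $\beta$, replace the interval by that translate. This process stops after $O(n)$ steps, with total displacement $O(n^2h_n)$. So for large $n$ it stays in a small neighbourhood of $I$.

We obtain intervals $J_n=[t_n,t_n+h_n]$ with $0<\beta_n=\beta(J_n)\to0$, all of whose translates by at most $nh_n$ have $\beta\le2\beta_n$. Using the best line for $J_n$, write
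$$\alpha(t_n+sh_n)=g_n\exp\big(sX_n+\beta_nF_n(s)\big),\qquad X_n\to0.$$
By the comparison above, on each bounded interval the $F_n$ are eventually continuous and uniformly bounded. For bounded $s,s'\in\mathbb R$ and $Z,Z'\in\mathfrak g$, the Campbell–Hausdorff formula gives
$$\exp(sX_n+\beta_nZ)\exp(s'X_n+\beta_nZ')=\exp\big((s+s')X_n+\beta_n(Z+Z')+o(\beta_n)\big). \tag{7}$$

Let $\mathcal R\subseteq\mathbb R^\omega$ be the divisible group of bounded sequences, and put $F((s_n))=\lim_\omega F_n(s_n)$. The best line on any unit interval in a bounded range of $s$ has the form $g_n\exp(\beta_nZ)\exp(s(X_n+\beta_nZ'))$, with $Z,Z'$ bounded. By (7), $F_n$ is within $2+o(1)$ of an affine function on that interval. Hence
$$\|F(s+r)+F(s-r)-2F(s)\|\le8\qquad(s,r\in\mathcal R,\ 0\le r\le\tfrac12). \tag{8}$$

*Step 2: $F$ is piecewise affine.* Let $\mathcal M$ consist of the sequences $\exp(s_nX_n+\beta_nZ_n)$ with $(s_n)$ and $(Z_n)$ bounded. By (7), $\mathcal M/\mathcal N$ is an abelian group, and there is a homomorphism $\iota$ from $\mathcal R\times\mathfrak g$ onto it which is injective on $\mathfrak g$.

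Apply Lemma 4.2 to $\alpha_n(s)=g_n^{-1}\alpha(t_n+sh_n)$, for which $a(s)=\iota(s,F(s))$. Every character $\chi$ of $\mathfrak g_d$ extends to $\mathcal M/\mathcal N$, and $\chi\circ a$ differs from $\chi\circ F$ by a character of $\mathcal R$. So $\|\chi\circ F\|_{B(\mathcal R)}\le C$, and Proposition 1.4(c) applies.

Since $\mathcal R$ has no proper subgroup of finite index, Proposition 1.4(b) shows that $F$ agrees with an affine map $F^0$ outside a finite union $S$ of cosets of proper subgroups.

*Step 3: $F$ is affine.* No finite union of cosets of proper subgroups covers the interval $[0,\frac12]$ of $\mathcal R$. For otherwise Proposition 1.4(b), applied to $\mathcal R/\mathbb Z$, would give a proper subgroup $\mathcal R'$ with $\mathcal R'+\mathbb Z=\mathcal R$. Then $\mathcal R/\mathcal R'$ would be non-trivial, cyclic and divisible.

So for each $s$ there is $r\in[0,\frac12]$ with $s\pm r\notin S$. By (8), $\|F-F^0\|\le4$ everywhere.

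Consider a piece as in Proposition 1.4(c). By Proposition 1.4(b), each point of its coset has the form $s_1-s_2+s_3$ with all $s_i$ in the piece. Thus an affine map into $\mathfrak g$ that is bounded on the piece is bounded on the coset, and is constant. Hence $F-F^0$ takes finitely many values.

The map $F^0$ is bounded on $[-1,1]$, so $F^0((s_n))=Z+(\lim_\omega s_n)Z'$ for some $Z,Z'\in\mathfrak g$. The functions $\|F_n(s)-Z-sZ'\|$ are continuous on $[0,1]$. By the intermediate value theorem, their limits along sequences $(s_n)$ in $[0,1]$ form an interval. This interval is a finite set containing zero. Therefore
$$\lim_\omega\sup_{0\le s\le1}\|F_n(s)-Z-sZ'\|=0.$$
By (7), along $\omega$ the map $\alpha$ is within $o(\beta_n)$ of a line on $J_n$. This contradicts the definition of $\beta_n$. ∎

**Lemma 4.4:** Let $H$ be a connected Lie group with Lie algebra $\mathfrak h$. If $O=H$ and $\alpha(e)=e$, then $\alpha$ is a homomorphism or an anti-homomorphism.

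**Proof:** By Lemma 4.3, $\alpha$ maps lines to lines. So $\alpha(\exp X)=\exp(LX)$ for a continuous homogeneous map $L:\mathfrak h\to\mathfrak g$. Near $e$, the map $\alpha$ preserves the midpoints $x\exp(\frac12\log(x^{-1}y))$. The midpoint of $\exp tX$ and $\exp tY$ is $\exp(\frac t2(X+Y)+O(t^2))$. Letting $t\to0$ shows that $L$ is linear.

Fix $X,Y\in\mathfrak h$ and $\xi\in\mathfrak g^*$. Put $\sigma=\xi(L[X,Y])$, $\sigma'=\xi([LX,LY])$ and $\mathfrak v=\operatorname{span}(LX,LY)$.

Take $\beta_n=n^{-2}$. Let $\mathcal M$ consist of the sequences $\exp(n^{-1}Z+n^{-2}Z'_n)$ with $Z\in\mathfrak v$ and $(Z_n')$ bounded. Then $\mathcal M/\mathcal N$ is the nilpotent group $\mathfrak v\times\mathfrak g$ with product
$$(Z_1,Z_1')(Z_2,Z_2')=\big(Z_1+Z_2,\ Z_1'+Z_2'+\tfrac12[Z_1,Z_2]\big).$$
Define $\mathcal H\subseteq H^\omega$ in the same way, using $\operatorname{span}(X,Y)$. The Heisenberg group $\mathbb H$ of the Appendix maps to the corresponding quotient of $\mathcal H$ by the homomorphism $(a,b,c)\mapsto(aX+bY,c[X,Y])$. By Lemma 4.2 and Proposition 1.4(a), composition with
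$$(a,b,c)\mapsto(aLX+bLY,\ cL[X,Y])$$
is a bounded map from $B(\mathcal M/\mathcal N)$ to $B(\mathbb H_d)$.

If $\sigma'=0$, then $(Z,Z')\mapsto e^{i\xi(Z')}$ is a character. So $e^{i\sigma c}\in B(\mathbb H)$, and $\sigma=0$ by Lemma A1(a).

If $\sigma'\ne0$, rescale $\xi$ so that $\sigma'=1$. Then $(aLX+bLY,Z')\mapsto(a,b,\xi(Z'))$ is a homomorphism from $\mathcal M/\mathcal N$ to $\mathbb H$. Lemma A1(b) gives $\sigma=\pm1$.

Thus the polynomial $(\sigma-\sigma')(\sigma+\sigma')$ in $(\xi,X,Y)$ vanishes identically, and so does one of its factors. Hence $L$ is a homomorphism or an anti-homomorphism of Lie algebras, and $\alpha$ has the corresponding property near $e$. Applying the first paragraph to translates of $\alpha$ shows that $\alpha$ is analytic. So the local identity extends to the connected manifold $H\times H$. ∎

**Proof:** (Theorem 4.1) After translating, we may assume that $e\in O$ and $\alpha(e)=e$.

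Suppose first that $G$ is a Lie group. Apply Lemma 4.3 to the left cosets of the one-parameter subgroups of $H$. It shows that $O$ is invariant under right multiplication by a dense subgroup, so $O=H$. It also gives
$$\alpha(h)^{-1}\alpha(hy^n)=\big(\alpha(h)^{-1}\alpha(hy)\big)^n\qquad(h\in H,\ n\in\mathbb Z) \tag{9}$$
for every $y$ on a one-parameter subgroup. Such elements are dense in any compact connected group. So by Proposition 1.4(e), (9) holds for $y$ in any compact subgroup of $H$.

Let $O_G$ be an open neighbourhood of $e$ in $G$ containing no non-trivial subgroup. Choose a compact normal subgroup $K\subseteq H$ with $H/K$ a Lie group and $\alpha(K)\subseteq O_G$. By (9), the open set $\{h:\alpha(h)^{-1}\alpha(hK)\subseteq O_G\}$ equals the closed set of those $h$ for which $\alpha$ is constant on $hK$. It is therefore all of $H$. So $\alpha$ factors through $H/K$, and Lemma 4.4 applies.

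For general $G$, take an open subgroup $G'$ as in Proposition 1.4(e). Restrict $\Phi$ to the subalgebras $A(G'/K')\subseteq A(G)$, where $K'$ is compact and $G'/K'$ is a Lie group. We find that $O=H$, that $\alpha(H)\subseteq G'$, and that $\alpha$ is a homomorphism or an anti-homomorphism modulo each $K'$. One of these alternatives holds for arbitrarily small $K'$, and hence for $\alpha$ itself. ∎

**Corollary 4.5:** Let $G$ and $H$ be locally compact groups with $H$ connected. If $A(G)$ and $A(H)$ are isomorphic as algebras, then $G\cong H$ as topological groups, and every such isomorphism is isometric.

**Proof:** In this case $\alpha$ is a homeomorphism, so $\theta$ is an isomorphism. Translations and inversion act isometrically on $A(G)$. ∎

We can now return to birepresentations.

**Corollary 4.6:** Let $\mathbb G$ be a locally compact quantum group and $H$ a connected locally compact group. Let $\Phi:L^1(\mathbb G)\to B(H)$ be a non-zero algebra homomorphism. Then there are a group-like unitary $g\in L^\infty(\mathbb G)$, a unitary birepresentation $X\in L^\infty(H)\,\bar\otimes\,L^\infty(\mathbb G)$ and a sign such that
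$$\Phi(f)=(\mathrm{id}\otimes f)\big((1\otimes g)X^{\pm1}\big)\qquad(f\in L^1(\mathbb G)).$$

**Proof:** By [15], the characters of $L^1(\mathbb G)$ are the group-like unitaries, which form a locally compact group $G$. By [5], they generate a copy of the group von Neumann algebra of $G$ in $L^\infty(\mathbb G)$. So the Gelfand transform maps $L^1(\mathbb G)$ onto $A(G)$.

Since $B(H)$ is an algebra of functions, $\Phi$ factors through $A(G)$. Take $g$ and $\theta$ from Theorem 4.1, and let $X$ be the function $h\mapsto\theta(h)$. The two birepresentation identities say that $\theta$ is multiplicative and that its values are group-like. ∎

**Remark 4.7:** For arbitrary $H$, Theorem 4.1 describes $\Phi$ on each connected component. It gives no information when $H$ is totally disconnected.

## Appendix

Let $\mathbb H=\mathbb R^3$ with product
$$(a,b,c)(a',b',c')=\big(a+a',\ b+b',\ c+c'+\tfrac12(ab'-ba')\big).$$
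Let $\sigma\ne0$. By the Stone–von Neumann theorem, the elements of $B(\mathbb H)$ of the form $e^{i\sigma c}f(a,b)$ are the functions
$$e^{i\sigma c}\int k(y+\tfrac a2,y-\tfrac a2)\,e^{i\sigma by}\,dy,$$
where $k$ is the kernel of a trace class operator on $L^2(\mathbb R)$. The norm of such a function is the trace norm of $k$.

**Lemma A1:** Let $\sigma\in\mathbb R$.

(a) If $e^{i\sigma c}\in B(\mathbb H)$, then $\sigma=0$.

(b) If composition with $(a,b,c)\mapsto(a,b,\sigma c)$ is bounded on $B(\mathbb H)$, then $\sigma=\pm1$.

**Proof:** (a) For $\sigma\ne0$, the functions $f$ above are square integrable, and the constant function is not.

(b) Let $\phi=\varepsilon^{-1/2}1_{[0,\varepsilon]}$ and $\psi=\varepsilon^{1/2}1_{[0,1/\varepsilon]}$. The function
$$u(a,b,c)=e^{ic}\int\phi(y+\tfrac a2)\psi(y-\tfrac a2)\,e^{iby}\,dy$$
has norm one.

Suppose that $\sigma\ne0,\pm1$, and put $\sigma_\pm=(\sigma\pm1)/2$. Then $u(a,b,\sigma c)$ corresponds to the kernel
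$$k(r,s)=|\sigma|\,\phi(\sigma_+r+\sigma_-s)\,\psi(\sigma_-r+\sigma_+s).$$
Its squared Hilbert–Schmidt norm is $|\sigma|$. By Schur's test, its operator norm is at most $|\sigma|\varepsilon|\sigma_+\sigma_-|^{-1/2}$. So its trace norm is at least $|\sigma_+\sigma_-|^{1/2}/\varepsilon$, which is unbounded as $\varepsilon\to0$.

Suppose finally that $\sigma=0$. Up to a constant factor, the norm of $u(a,b,0)$ in $B(\mathbb R^2)$ is the $L^1$-norm of
$$(y,p)\mapsto\int\phi(y+\tfrac a2)\psi(y-\tfrac a2)\,e^{-iap}\,da.$$
This function is bounded by $2\varepsilon$, while its $L^2$-norm is non-zero and independent of $\varepsilon$. So its $L^1$-norm is again unbounded. ∎
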